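\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pr}{\mathbf P}
\newcommand{\e}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\sT}{\mathsf T}
\newcommand{\sR}{\mathsf R}

\begin{document}
\title[Critical Ising correlations in cones]
{Exact asymptotics for critical Ising correlations in cones and other
domains above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_D(x,y)$ be the two-point function of the critical nearest-neighbour
Ising model on $D\cap\Z^d$, $d\ge5$, with free boundary conditions. We show
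that, for every non-tangentially accessible domain $D$, the ratio of $S_D$ to
the Dirichlet Green function of $D$ converges to a constant at a polynomial
rate when $x$ and $y$ move away from each other and from the boundary. This
gives the decay of correlations in cones and, in particular, the
angle-dependent correlation exponents at an edge predicted by Cardy.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider the nearest-neighbour Ising model with free boundary conditions on a
finite set $\Lambda\subset\Z^d$,
$$
\langle F\rangle_{\Lambda,\beta}=\frac1Z\sum_{\sigma\in\{-1,1\}^\Lambda}F(\sigma)
\exp\Big\{\beta\sum_{\{x,y\}\subset\Lambda,\ |x-y|=1}\sigma_x\sigma_y\Big\}.
$$
For infinite $\Lambda$ one takes the limit along finite subsets. Let $\beta_c$
be the critical inverse temperature of $\Z^d$. For an open set $D\subset\R^d$
put
$$
S_D(x,y):=\langle\sigma_x\sigma_y\rangle_{D\cap\Z^d,\beta_c},
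$$
and let $S_D(x,y)=0$ if one of the two sites is not in $D$. For $D=\R^d$ we
drop the index and write $S(x)=S(0,x)$. We always assume that $d\ge5$. Our
purpose is to describe how the boundary of $D$ affects the decay of $S_D$.

In the whole space the order of magnitude is known. The infrared bound and the
lower bound of Duminil-Copin and Panis \cite{DP} give $S(x)\asymp|x|^{2-d}$.
(We write $a\asymp b$ if $a/b$ stays between two positive constants.) For
sufficiently large $d$, Sakai \cite{S07,S22} has shown by the lace expansion
that $|x|^{d-2}S(x)$ converges.

Near a free boundary the exponents change. Mean-field theory suggests that
$S_D$ behaves like the Green function $G_D$ of the Dirichlet Laplacian, which
we normalise so that $G_{\R^d}(x,y)=|x-y|^{2-d}$. For the wedge
$$
K_\alpha:=\{(r\cos\varphi,r\sin\varphi):\ r>0,\ 0<\varphi<\alpha\}\times\R^{d-2}
$$
Cardy \cite{C83} predicted in this way that correlations decay with exponent
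$d-2+\pi/\alpha$ from the edge into the bulk and with exponent
$d-2+2\pi/\alpha$ along the edge. Similar predictions for corners and cones are
surveyed by Igl\'oi, Peschel and Turban \cite{IPT}. We are not aware of a proof
of them for the Ising model in any dimension $d\ge5$. The closest rigorous
results that we know concern high-dimensional percolation in a coordinate
half-space. There the two-point function has been found up to constants by
Chatterjee and Hanson \cite{CH} and by Panis and Schapira \cite{PS}.

We shall work with the following domains. Set
$\delta(x):=\operatorname{dist}(x,D^c)$. For $L\ge1$ and a non-empty open set
$D\ne\R^d$ write $D\in\mathcal D(L)$ if
\begin{itemize}
\item[(D1)] any $x,y\in D$ are joined in $D$ by a curve of length at most
$L|x-y|$, every point $z$ of which is within arc length $L\delta(z)$ of one of
the endpoints;
\item[(D2)] for all $z\in\partial D$ and $r>0$ the set $B(z,r)\setminus D$
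contains a ball of radius $r/L$.
\end{itemize}
Here $B(z,r)$ is the open Euclidean ball. These are the non-tangentially
accessible domains of Jerison and Kenig \cite{JK}, with the conditions imposed
at all scales. The class $\mathcal D(L)$ is invariant under rotations,
translations and dilations. Every bounded Lipschitz domain and every domain
above a Lipschitz graph belongs to it for some $L$. This includes all open
convex cones other than $\R^d$ and all wedges $K_\alpha$, $0<\alpha<2\pi$.

\begin{theorem}\label{T1}
There exists $A=A(d)\in(0,\infty)$ with the following property. For every $L$
one can find $\kappa>0$ and $C<\infty$ such that
\begin{equation}\label{T1.1}
\left|\frac{S_D(x,y)}{A\,G_D(x,y)}-1\right|\le
C\big(\min\{\delta(x),\delta(y),|x-y|\}\big)^{-\kappa}
\end{equation}
for all $D\in\mathcal D(L)$ and all $x,y\in\Z^d$ for which the minimum is at
least $C$.
\end{theorem}

\begin{remark}
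No relation between $|x-y|$ and the distances to the boundary is required.
Thus $S_D\asymp G_D$ up to a boundary layer of bounded width. To enter this
layer one can use Griffiths' inequality: if $x$ and $x'$ are joined in $D$ by a
lattice path with $j$ steps, then
\begin{equation}\label{move}
S_D(x,y)\ge(\tanh\beta_c)^jS_D(x',y).
\end{equation}
Some condition of this kind is needed, since sites close to $\partial D$ may be
isolated in the graph $D\cap\Z^d$.
\hfill$\diamond$
\end{remark}

Let now $K\in\mathcal D(L)$ be a cone with vertex at the origin. Let $u$ be the
positive harmonic function in $K$ which vanishes on $\partial K$ and is
homogeneous of some degree $p>0$. Then $p(p+d-2)$ is the first Dirichlet
eigenvalue of $K\cap\mathbb S^{d-1}$. We normalise $u$ so that, for fixed $x$,
\begin{equation}\label{Gcone}
G_K(x,y)=u(x)u(y)|y|^{2-d-2p}+o(|y|^{2-d-p}),\quad|y|\to\infty.
\end{equation}
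Denote by $K_*$ the set of sites which are joined by lattice paths in $K$ to
sites arbitrarily far from $\partial K$. For cones we obtain exact asymptotics
at every starting point, including those next to the vertex.

\begin{theorem}\label{T2}
There exist $\kappa>0$ and a function $V\ge0$ such that, for every site $x\in K$,
\begin{equation}\label{T2.1}
S_K(x,y)=V(x)\frac{u(y)}{|y|^{d-2+2p}}+O\big(|y|^{2-d-p-\kappa}\big),
\quad y\in K,\ |y|\to\infty.
\end{equation}
The function $V$ is positive exactly on $K_*$, and
$V(x)=Au(x)(1+O(\delta(x)^{-\kappa}))$ as $\delta(x)\to\infty$.
\end{theorem}

For the wedge $p=\pi/\alpha$, so \eqref{T2.1} gives the first of Cardy's
exponents. The second one follows from Theorem~\ref{T1}.

\begin{corollary}\label{C1}
Let $0<\alpha<2\pi$. For every $x\in(K_\alpha)_*$,
$$
S_{K_\alpha}(x,x+ne_d)\asymp n^{2-d-2\pi/\alpha},\quad n\to\infty.
$$
\end{corollary}

Aizenman \cite{A82} and Fr\"ohlich \cite{F82} proved that scaling limits are
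Gaussian for $d\ge5$. Theorem~\ref{T1} identifies the limit in a bounded domain
as the Gaussian free field with zero boundary values.

\begin{corollary}\label{C2}
Let $D\in\mathcal D(L)$ be bounded and $g\in C_c(D)$. Under the critical measure
on $nD\cap\Z^d$ the variable $n^{-(d+2)/2}\sum_zg(z/n)\sigma_z$ converges in
distribution to a centred normal variable with variance
$A\iint g(x)g(y)G_D(x,y)\,dx\,dy$.
\end{corollary}

\vspace{6pt}

The proofs rest on two local statements. Extend $S_D$ to $\R^d\times\R^d$ by
rounding both arguments to the nearest site. Fix a smooth radial probability
density $\phi$ supported in $B(0,1)$, and put $\phi_r(z)=r^{-d}\phi(z/r)$ and
$f_r=\phi_r*f$. The first statement says that $S_D$ is almost harmonic.

\begin{proposition}\label{P1}
There exist $\varepsilon>0$ and $C$, depending only on $d$, such that the
following holds. Let $D$ be any open set, $x\in\Z^d$ and $f=S_D(x,\cdot)$. If
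$r\ge1$ and $B(y,6r)\subset D\setminus\{x\}$, then
$$
|f(y)-f_r(y)|+r^2|\Delta f_r(y)|\le Cr^{-\varepsilon}\sup_{B(y,6r)}f.
$$
\end{proposition}

The second one says that a free boundary acts as a Dirichlet boundary.

\begin{proposition}\label{P2}
There exist $\varepsilon>0$ and $C$, depending only on $d$ and $L$, such that
the following holds. Let $D\in\mathcal D(L)$, $x\in\Z^d$ and $f=S_D(x,\cdot)$.
If $r\ge2$ and $x\notin B(y,r)$, then
$$
f(y)\le C(\log r)^4\Big(\frac{1+\delta(y)}r\Big)^\varepsilon\sup_{B(y,r)}f.
$$
\end{proposition}

To prove Proposition~\ref{P1} we write $S_D$ as a sum over paths, using a
variant of Aizenman's backbone representation \cite{A82}, and cut the path at an
independent geometric time. This produces a transfer operator, as in the
off-critical theory of Campanino, Ioffe and Velenik \cite{CIV}. By the mixing
theorem of Aizenman and Duminil-Copin \cite{ADC}, this operator nearly forgets
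the past of the path in one step. (Panis \cite{P24} used the same theorem to
construct the incipient infinite cluster and to find the asymptotics of the
susceptibility.) The mixing rate is only logarithmic. However, we need it only
to sum a Neumann series, and so it does not enter the error term.

Having the two propositions, we compare $S_D$ with $AG_D$ first far from the
boundary and then halve the distance to the boundary repeatedly. Comparison with
a harmonic function along a geometric sequence of scales, with multiplicative
losses whose product converges, is a technique used by Denisov and Wachtel for
random walks in cones \cite{DW15} and above curved boundaries \cite{DW16}.

\section{A path representation}

\subsection{Known results}
The constants $c,C$ depend only on $d$ and, when $D\in\mathcal D(L)$, on $L$.
For $\ell\ge1$ set
$$
\lambda:=\ell^{-2},\qquad q:=(1+\lambda)^{-1},\qquad
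\tanh\beta_\ell:=q\tanh\beta_c.
$$
A superscript $\ell$ means that $\beta_c$ is replaced by $\beta_\ell$. We use
Griffiths' inequalities freely. In particular, correlations increase with the
couplings. We also need the following four facts.

Since $\beta_c-\beta_\ell\ge c\lambda$, Theorem 1.4 and Remark 1.7 of \cite{DP}
give, together with the infrared bound,
\begin{equation}\label{DP}
S(x)\asymp(1+|x|)^{2-d},\qquad S^\ell(x)\le C(1+|x|)^{2-d}e^{-c|x|/\ell}.
\end{equation}

By \cite{MMS}, $S(x)$ is non-increasing in each $|x_i|$. Summing along
coordinate lines, we get
\begin{equation}\label{MMS}
\sum_{|x|\le R}|S(x-z)-S(x)|\le C|z|R,\quad|z|\le R.
\end{equation}

For arbitrary ferromagnetic pair couplings, let $U_4(x_1,\dots,x_4)$ be the
four-point function minus the sum of its three Wick pairings. The Lebowitz
inequality and the tree diagram bound state that
\begin{equation}\label{tree}
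0\le-U_4(x_1,\dots,x_4)\le2\sum_w\prod_{i=1}^4\langle\sigma_{x_i}\sigma_w\rangle,
\end{equation}
see \cite{A82}.

Finally, we call the edges of $\Z^d$ \emph{bonds}. A current with sources $x,y$
is a function $\mathbf n$ from bonds to non-negative integers whose sum over the
bonds at $z$ is odd exactly for $z\in\{x,y\}$. Let $\pr^{xy}$ be the
infinite-volume limit of the probability measures on such currents with weights
$\prod_b\beta_c^{\mathbf n_b}/\mathbf n_b!$. Write $\Lambda_n=[-n,n]^d$. By
Theorem 6.4 of \cite{ADC}, there exists $a_0\ge2$ such that
\begin{equation}\label{mix}
\big|\pr^{xy}(E\cap F)-\pr^{xy'}(E)\pr^{x'y}(F)\big|\le C\big(\log(N/n)\big)^{-c}
\end{equation}
whenever $n$ is large, $N\ge n^{a_0}$, $x,x'\in\Lambda_n$,
$y,y'\notin\Lambda_N$, the event $E$ depends on the bonds in $\Lambda_n$ and $F$
depends on the bonds outside $\Lambda_N$.

\subsection{Paths and their weights}
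We first pass to a graph of degree at most three, a device that goes back to
Fisher \cite{F66}. Fix a tree with $2d$ leaves whose other vertices have degree
three. Replace every site by a copy of this tree and attach the $2d$ bonds of
the site to different leaves, in a translation invariant way. Denote the
resulting graph by $\G$. The leaves have degree two in $\G$, and we call them
\emph{ports}. A vertex $v$ is placed at the site $\bar v$ of its tree. Thus
subsets of $\R^d$ are also sets of vertices. A site is identified with its first
port when necessary.

Give the weight $t_b=\tanh\beta_c$ to bonds and the weight $t_b=1$ to the edges
of the trees. For a finite set $U\subset\G$ consider the Ising measure
proportional to $\prod_{b=vw\subset U}(1+t_b\sigma_v\sigma_w)$, and let $S_U$ be
its two-point function, extended by zero outside $U$. Edges of weight one force
equal spins, so for $U=D$ this agrees with the earlier definition. Let $Z_U$ be
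the sum of $\prod_{b\in\omega}t_b$ over all subgraphs $\omega$ of $U$ with even
degrees.

By a \emph{path} we mean a self-avoiding path in $\G$ that starts and ends at a
port. We write $|\gamma|$ for its number of bonds, $\gamma_*$ for its last vertex
and $\gamma^\circ$ for the set of its other vertices. Put
$$
\rho_U(\gamma):=1\{\gamma\subset U\}(\tanh\beta_c)^{|\gamma|}
\frac{Z_{U\setminus\gamma^\circ}}{Z_U}.
$$
A subgraph with odd degrees exactly at two ports $v,w$ is the disjoint union of
a path $\gamma$ from $v$ to $w$ and of cycles. Moreover, no cycle in
$U\setminus\gamma^\circ$ contains $w$. Hence the high-temperature expansion gives
the first of the identities
\begin{equation}\label{paths}
S_U(v,w)=\sum_{\gamma:v\to w}\rho_U(\gamma),\qquad
\rho_U(\gamma\gamma')=\rho_U(\gamma)\rho_{U\setminus\gamma^\circ}(\gamma').
\end{equation}
The second one, for a concatenation $\gamma\gamma'$, is clear from the definition.

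The ratio $Z_U/Z_{U\setminus\gamma^\circ}$ is the expectation of
$\prod(1+t_b\sigma_v\sigma_w)$, taken over the edges $b=vw$ of $U$ that touch
$\gamma^\circ$, in the model where these edges are deleted. It therefore
increases with all weights. Consequently,
\begin{equation}\label{mono}
\rho_U(\gamma)\le\rho_{U'}(\gamma)\ \text{ if }\gamma\subset U'\subset U,
\qquad q^{|\gamma|}\rho_U(\gamma)\le\rho_U^\ell(\gamma).
\end{equation}

Cut a path at the ports $w_0,\dots,w_k$ and sum over the pieces, starting with
the last one. By \eqref{paths},
\begin{equation}\label{chain}
\sum_{\gamma:w_0\to w_1\to\dots\to w_k}\rho_U(\gamma)\le\prod_{i=1}^kS_U(w_{i-1},w_i).
\end{equation}
If the $i$th piece $\gamma_i$ carries an additional factor $q^{|\gamma_i|}$, then
the $i$th factor on the right can be replaced by $S_U^\ell(w_{i-1},w_i)$. A path
that meets the tree of a site passes through one of its ports. So \eqref{chain}
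holds, up to a factor $C^k$, also for visits to prescribed sites.

For infinite $U$ define $S_U$ and $\rho_U$ as monotone limits. By \eqref{chain}
and \eqref{DP}, the paths from $v$ to $w$ that leave a large ball $B(v,R)$ have
total weight at most $CR^{3-d}$, uniformly in finite $U$. Therefore
\eqref{paths}--\eqref{chain} hold for all $U$.

\begin{lemma}\label{L.remove}
Let $v,w$ be ports and $v\in U'\subset U$. Then
\begin{equation}\label{remove}
0\le S_U(v,w)-S_{U'}(v,w)\le\sum_{\gamma:v\to w}|\rho_U(\gamma)-\rho_{U'}(\gamma)|
\le2\sum_{\gamma:v\to w,\ \gamma\not\subset U'}\rho_U(\gamma).
\end{equation}
Furthermore, if $R$ is large and $|v-w|\le R/4$, then
\begin{equation}\label{exit}
\sum_{\gamma:v\to w,\ \gamma\not\subset B(v,R)}\rho_U(\gamma)\le CR^{2-d}(\log R)^4.
\end{equation}
\end{lemma}

\begin{proof}
Denote the last sum in \eqref{remove} by $\Sigma$. By \eqref{mono}, the paths
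contained in $U'$ contribute $S_{U'}(v,w)-S_U(v,w)+\Sigma\le\Sigma$ to the middle
sum. The other paths contribute $\Sigma$. This proves \eqref{remove}.

Note next that, for every $n\ge0$,
\begin{equation}\label{geom}
1=\lambda\sum_{j=1}^nq^j+q^n\le\lambda n+q^n.
\end{equation}
Take $\ell=R/\log^2R$. For a path in \eqref{exit}, let $n$ be the number of bonds
between its first exit from $B(v,R)$ and its next entrance to $B(v,R/2)$. Then
$n$ is at most $2d$ times the number of visited sites outside $B(v,R/2)$. By
\eqref{chain}, the term $\lambda n$ contributes at most
$$
C\lambda\sum_{|z-v|\ge R/2}S(v,z)S(z,w)\le C\lambda R^{4-d}.
$$
Cutting at the exit and at the entrance, we see that the term $q^n$ contributes
at most $CR^{2d}e^{-cR/\ell}$.
\end{proof}

Let $\mathcal P_v$ be the set of paths from $v$ whose last edge is a bond.

\begin{lemma}\label{L.cut}
If $R\ge1$ and $x\notin B(v,R+1)$, then
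\begin{multline}\label{cut}
0\le S_U(v,x)-\lambda\sum_{\gamma\in\mathcal P_v,\ \gamma\subset B(v,R)}
q^{|\gamma|}\rho_U(\gamma)S_{U\setminus\gamma^\circ}(\gamma_*,x)\\
\le CRe^{-cR/\ell}\max_{B(v,R+1)}S_U(\cdot,x).
\end{multline}
In particular, for sites $y$ and $x\notin B(y,R+1)$,
\begin{equation}\label{SL1}
S_D(y,x)\le C\Big(\lambda\sum_zS^\ell_{D\cap B(y,R)}(y,z)+Re^{-cR/\ell}\Big)
\max_{B(y,R+1)}S_D(\cdot,x).
\end{equation}
Moreover, for all sites $x,y$,
\begin{equation}\label{SL2}
S_D(y,x)\le S^\ell(y,x)+C\lambda\sum_zS_D^\ell(y,z)S_D(z,x).
\end{equation}
\end{lemma}

\begin{proof}
Multiply the weight of a path from $v$ to $x$ by the identity in \eqref{geom},
where the path first leaves $B(v,R)$ through its $(n+1)$th bond. In the term
$\lambda q^j$ cut the path after its $j$th bond and use \eqref{paths}. This gives
the sum in \eqref{cut}. In the term $q^n\le2q^{n+1}$ cut it at the exit and use
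\eqref{chain} and \eqref{DP}. This gives the right-hand side of \eqref{cut}.
Now \eqref{SL1} follows from \eqref{mono}. For \eqref{SL2} repeat the argument
with $n=|\gamma|$.
\end{proof}

\section{Proof of Proposition \ref{P1}}

We may assume that $r$ is large. Set
$$
\eta:=\frac1{10a_0d^2},\qquad\theta:=r^{-\eta},\qquad\ell:=\theta r,\qquad
m:=\lceil\theta^{-3}\rceil.
$$
Until the last step we assume only that $B(y,5r)\subset D\setminus\{x\}$.

\subsection{The transfer operator}
A \emph{state} is a pair $\xi=(v,\cA)$, where $v$ is a port and
$\cA\subset B(v,m)\setminus\{v\}$ is a set of vertices. Its position is
$\bar\xi:=\bar v$. A site $z$ is identified with the state $(z,\emptyset)$. Every
path defines the state
$$
\xi(\gamma):=\big(\gamma_*,\gamma^\circ\cap B(\gamma_*,m)\big).
$$
Define a translation invariant kernel $\sT$ on states by
$$
\sT\Phi(v,\cA):=\lambda\sum_{\gamma\in\mathcal P_v}q^{|\gamma|}
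\rho_{\G\setminus\cA}(\gamma)\Phi(\xi(\gamma)).
$$
It does not depend on $D$, $x$ or $y$. We measure kernels by the
submultiplicative norm
$$
\|\mathsf K\|:=\sup_\xi\sum_{\xi'}|\mathsf K(\xi,\xi')|
\big(1+|\bar\xi'-\bar\xi|/\ell\big)^3.
$$
By \eqref{mono},
\begin{equation}\label{Tbound}
\sum_{\xi':\ \bar\xi'=z}\sT(\xi,\xi')\le C\lambda S^\ell(z-\bar\xi).
\end{equation}
Hence $\|\sT\|\le C$, and this remains true with the power $6$ instead of $3$.

Let $F_0$ be the maximum of $S_D(x,\cdot)$ over the sites of $B(y,5r)$. There is
nothing to prove if $F_0=0$. Put
$$
F(v,\cA):=F_0^{-1}S_{D\setminus\cA}(v,x)1\{v\in B(y,5r)\}\in[0,1].
$$

\begin{lemma}\label{L.T}
If $\bar\xi\in B(y,3r)$, then $|F(\xi)-\sT F(\xi)|\le C\theta^{5/2}$.
\end{lemma}

\begin{proof}
Let $\xi=(v,\cA)$. Apply \eqref{cut} with $U=D\setminus\cA$ and
$R=\ell\log^2r$, and divide by $F_0$. The error is smaller than any power of
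$1/r$. We make three changes in the resulting sum.

First we replace $F_0^{-1}S_{D\setminus(\cA\cup\gamma^\circ)}(\gamma_*,x)$ by
$F(\xi(\gamma))$. By \eqref{remove} and \eqref{chain}, these differ by at most
$C\sum_zS(\gamma_*,z)$. Here $z$ runs over the sites met by $\cA$ and the sites
outside $B(\gamma_*,m)$ met by $\gamma$. The former contribute in total at most
$C\lambda m^d$, because $S*S$ is bounded. By \eqref{chain}, the latter contribute
at most
\begin{equation}\label{bubble}
C\lambda\sum_{z,z':\ |z-z'|\ge m}S^\ell(v,z)S^\ell(z,z')S(z',z)\le Cm^{4-d}.
\end{equation}
Both bounds are $O(\theta^3)$.

Next we replace $\rho_{D\setminus\cA}$ by $\rho_{\G\setminus\cA}$. Since
$B(v,r)\subset D$, Lemma~\ref{L.remove} bounds the cost by
$$
C\lambda R^dr^{2-d}(\log r)^4=C\theta^{d-2}(\log r)^{2d+4}\le C\theta^{5/2}.
$$

Finally we add the paths that leave $B(v,R)$. By \eqref{chain}, their mass is at
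most $CRe^{-cR/\ell}$. The sum has now become $\sT F(\xi)$.
\end{proof}

\subsection{Loss of memory}

\begin{lemma}\label{L.mix}
Let $\mu>0$. For all sufficiently large $r$ there is a translation invariant
function $\psi$ from states to $[0,1]$ such that the kernel
$$
\sR(\xi,\cdot):=\sT(\xi,\cdot)-\psi(\xi)\sT(\bar\xi,\cdot)
$$
satisfies $\|\sT\sR\|\le\mu$. Moreover, for all sites $z$ with $|z|\le m$,
\begin{equation}\label{shift}
\sum_\xi|\sT(z,\xi)-\sT(0,\xi)|(1+|\bar\xi|/\ell)^3\le\mu.
\end{equation}
\end{lemma}

\begin{proof}
All kernels involved have bounded sixth moments on the scale $\ell$. By the
Cauchy--Schwarz inequality, it suffices to prove both bounds for the unweighted
norm $\|\cdot\|_1$.

Fix large $M$ and $m_0$. Below $o(1)$ refers to $r\to\infty$ with $M,m_0$ fixed.
For $\xi=(v,\cA)$ put $\cA_0:=\cA\cap B(v,m_0)$ and
$$
\psi(\xi):=\frac{S_{\G\setminus\cA_0}(v,\bar v+z_0)}{S(z_0)},\qquad
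z_0:=\lceil\ell\rceil e_1.
$$
Let $\mathcal W$ be the set of ports $w$ with $\ell/M\le|w|\le M\ell$. If
$|\bar\xi|\le m$, then by \eqref{Tbound} the paths ending outside $\mathcal W$
contribute at most $CM^{-2}$ to the mass of $\sT(\xi,\cdot)$.

\emph{Step 1.} Consider a state $(v,\cA_0)$ such that either $\bar v=0$ and
$\cA_0\subset B(0,m_0)$, or $|v|\le m$ and $\cA_0=\emptyset$. Let
$w\in\mathcal W$, $|\Phi|\le1$ and
$$
g(\gamma):=q^{|\gamma|}\Phi(\xi(\gamma))1\{\text{the last edge of $\gamma$ is a bond}\}.
$$
Take a current with sources $\bar v,\bar w$, and write $\pr^{vw}$ for its law.
The bonds with odd current extend in exactly one way to a subgraph $\omega$ of
$\G$ with odd degrees exactly at $v$ and $w$. The extension in the tree of a site
depends on the current only through the bonds at this site. In finite volume the
law of $\omega$ is proportional to $\prod_{b\in\omega}t_b$. Let $\Gamma$ be the
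path from $v$ to $w$ in $\omega$, and let $E$ be the event that no edge of
$\omega$ touches $\cA_0$. Then
\begin{equation}\label{current}
\rho_{\G\setminus\cA_0}(\gamma)=\pi^{-1}S(v,w)\pr^{vw}(\Gamma=\gamma,E),\qquad
\pi:=\lim_{U\uparrow\G}\frac{Z_{U\setminus\cA_0}}{Z_U}\ge2^{-3|\cA_0|}.
\end{equation}
Indeed, this holds in finite volume by the definition of $\rho$, and the event
is local. Taking $\cA_0=\emptyset$ and using \eqref{paths}, we see that $\Gamma$
is almost surely finite.

Let $N=\lfloor\ell^{1/d^2}\rfloor$ and $N'=\ell^{1/d}$. Let $\Gamma'$ be the part
of $\Gamma$ from its last visit to $\Lambda_{N+1}$ onwards. It is found by
following $\omega$ from $w$. So it is a function of the current outside
$\Lambda_N$, and this function does not depend on $v$. By \eqref{chain} and
\eqref{DP}, the probability that $\Gamma$ leaves $B(0,N')$ and later visits
$\Lambda_{N+1}$ is at most $CN^d(N')^{3-d}=o(1)$. Outside this event
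$\xi(\Gamma)=\xi(\Gamma')$ and $|\Gamma|-|\Gamma'|\le C(N')^d=C\ell$. Hence
$$
\e^{vw}|g(\Gamma)-g(\Gamma')|=o(1).
$$
Our choice of $\eta$ ensures that $(m+1)^{a_0}\le N$. Thus \eqref{mix} gives
$$
\e^{vw}[g(\Gamma');E]=\pr^{v,\bar v+z_0}(E)\,\e^{0w}g(\Gamma')+o(1).
$$
Summing \eqref{current} over $\gamma$, we find that
$\pr^{v,\bar v+z_0}(E)=\pi\psi(v,\cA_0)$. As a result,
$$
\sum_{\gamma:v\to w}\rho_{\G\setminus\cA_0}(\gamma)g(\gamma)
=S(v,w)\big(\psi(v,\cA_0)\e^{0w}g(\Gamma')+o(1)\big),
$$
uniformly in $v,\cA_0,w$ and $\Phi$. We compare this with the same formula for
the state $0$, multiply by $\lambda$ and sum over $w\in\mathcal W$. Using
\eqref{MMS} to replace $S(v,w)$ by $S(0,w)$, we obtain
\begin{equation}\label{step1}
\big\|\sT((v,\cA_0),\cdot)-\psi(v,\cA_0)\sT(0,\cdot)\big\|_1\le CM^{-2}+o(1).
\end{equation}
Since $\psi(z,\emptyset)=1$, this proves \eqref{shift}.

\emph{Step 2.} For an arbitrary state $\xi=(v,\cA)$ let $b(\xi)$ be the sum of
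$S(v,z)$ over the sites $z$ met by $\cA\setminus\cA_0$. Assume, as we may, that
$\bar v=0$. By \eqref{remove} and \eqref{chain},
$$
\lambda\sum_{w\in\mathcal W}\sum_{\gamma:v\to w}
|\rho_{\G\setminus\cA}(\gamma)-\rho_{\G\setminus\cA_0}(\gamma)|\le CM^2b(\xi).
$$
Together with \eqref{step1}, this yields
$\|\sR(\xi,\cdot)\|_1\le CM^{-2}+CM^2b(\xi)+o(1)$. The computation
\eqref{bubble}, with $m_0$ instead of $m$, shows that $\sT b\le Cm_0^{4-d}$.
Consequently,
$$
\sup_\xi\|\sT\sR(\xi,\cdot)\|_1\le CM^{-2}+CM^2m_0^{4-d}+o(1).
$$
It remains to choose first $M$, then $m_0$ and then $r$ large.
\end{proof}

\subsection{A convolution equation}
In this subsection $f$ denotes the restriction of $F$ to sites, that is,
$S_D(x,\cdot)$ normalised and set to zero outside $B(y,5r)$. We regard it also as
the function $\xi\mapsto f(\bar\xi)$ on states.

Write $\Phi\approx\Psi$ if $\Phi-\Psi$ is $O(1)$ everywhere and, for each fixed
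$a<3$, is $O(\theta^{5/2})$ on $B(y,ar)$. A kernel of bounded norm preserves this
relation, because its jumps longer than $cr$ have mass $O(\theta^3)$.

Lemma~\ref{L.T} says that $F\approx\sT F$. Using it at $\xi$ and at $\bar\xi$, we
get $F\approx\psi f+\sR F$. Hence $F\approx\sT(\psi f)+\sT\sR F$ and, for
$\mu\le1/2$,
$$
F\approx(I-\sT\sR)^{-1}\sT(\psi f).
$$
Evaluating this at sites, we arrive at
\begin{equation}\label{conv}
f(z)\approx\sum_{h\in\Z^d}k(h)f(z+h).
\end{equation}
The function $k$ does not depend on $D,x,y$. Write $k=k_0+k_1$, where $k_0$ comes
from the first term of the Neumann series. With
$\|k\|:=\sum_h|k(h)|(1+|h|/\ell)^3$, the bounds \eqref{Tbound} and \eqref{shift}
give
\begin{equation}\label{k}
0\le k_0\le C\lambda S^\ell,\qquad\|k_1\|\le C\mu,\qquad
\max_{|z|\le m}\|k(\cdot-z)-k\|\le C\mu,
\end{equation}
where $C$ does not depend on $\mu$. Relation \eqref{conv} concerns the original
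Ising model and holds for all $D,x,y$. We may therefore average $k$ over the
symmetries of $\Z^d$ that fix the origin. This preserves \eqref{k}, and from now
on $k$ is symmetric.

To find the total mass of $k$, apply \eqref{conv} with $D=\R^d$ and $z=y=0$.
Undo the normalisation and sum over $R\le|x|\le2R$, where $R\to\infty$. The sum
of $S(x)$ over this annulus is of order $R^2$. It changes by $O(rR)$ under a shift
of length at most $5r$. Therefore
\begin{equation}\label{mass}
\sum_hk(h)=1+O(\theta^{5/2}).
\end{equation}
For small $\mu$ it follows that $\sum k_0\ge1/2$. By \eqref{k}, a ball of radius
$c\ell$ has $k_0$-mass at most $1/4$. So we can fix $\mu$ so small that
$\sum_h|h|^2k(h)\ge c\ell^2$ and that $C\mu\le1/2$ in \eqref{k}.

Relation \eqref{conv} extends to real $z$ by rounding. Convolve it with $\phi_r$.
The third derivatives of $f_r$ are $O(r^{-3})$. Thus Taylor's formula, the
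symmetry of $k$ and \eqref{mass} yield
$$
\frac1{2d}\Delta f_r(y)\sum_h|h|^2k(h)=O(\theta^{5/2})+O(\theta^3).
$$
In other words,
\begin{equation}\label{lap}
r^2|\Delta f_r(y)|\le Cr^{-\eta/2}.
\end{equation}

We also need to exclude oscillations on the lattice scale. Let
$g(z)=f(z+e_i)-f(z)$. This function satisfies \eqref{conv} too, and
$$
g(z)=\frac{f(z+me_i)-f(z)}m+\frac1m\sum_{j=0}^{m-1}\big(g(z)-g(z+je_i)\big).
$$
The first term is $O(\theta^3)$. By the last bound in \eqref{k}, the second one is
$\approx\mathsf Kg$ for a kernel with $\|\mathsf K\|\le1/2$. Applying
$(I-\mathsf K)^{-1}$, we conclude that $g\approx0$. In particular,
\begin{equation}\label{micro}
|f(y)-f_s(y)|\le C\theta^{3/2}\quad\text{for }1\le s\le2/\theta.
\end{equation}

We now return to $f=S_D(x,\cdot)$ and assume that
$B(y,6r)\subset D\setminus\{x\}$. Let $F_1$ be the supremum of $f$ over this ball,
and let $1/\theta\le s\le r/2$. Apply \eqref{lap} with radius $s$ at the points of
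$B(y,2s)$, and with radius $2s$ at the points of $B(y,s)$. As $\phi$ is radial,
both $f_s(y)$ and $f_{2s}(y)$ are within $Cs^{-\eta/2}F_1$ of
$\phi_s*\phi_{2s}*f(y)$. Summing over $s=2^{-j}r\ge1/\theta$ and using
\eqref{micro}, we obtain $|f(y)-f_r(y)|\le Cr^{-\eta^2/2}F_1$. Together with
\eqref{lap}, this proves Proposition~\ref{P1}.

\section{Proof of Proposition \ref{P2}}

By \eqref{mono}, removing vertices increases the weights of the remaining paths.
So the decay at the boundary cannot be read off from the paths in the whole space.
We prove it first at a coordinate hyperplane, and then place cubes in the
complement of $D$.

\subsection{Flat boundaries}
Let $\mathbb H=\{z:z_1>0\}$ and $\chi_j:=\sum_zS^\ell_{\mathbb H}(je_1,z)$.

\begin{lemma}\label{L.flat}
For every fixed $j\ge1$ we have $\chi_j=o(\ell^2)$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
As in \eqref{move}, $\chi_j\le C^j\chi_1$, so it suffices to take $j=1$. Let
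$\Pi=\{z\in\Z^d:z_1=0\}$ and $z'=z+e_1$. Give the coupling $J\in[0,\beta_\ell]$ to
the bonds $zz'$, $z\in\Pi$, and the coupling $\beta_\ell$ to all other bonds.
Denote the two-point function by $s_J$, so that $s_0\le s_J\le S^\ell$. For
$x\notin\mathbb H$ and $y\in\mathbb H$ we have $s_0(x,y)=0$ and
\begin{equation}\label{deriv}
s_J(x,y)=\int_0^J\sum_{z\in\Pi}\big[s_t(x,z)s_t(z',y)+s_t(x,z')s_t(z,y)
+U_4(x,y,z,z')\big]dt,
\end{equation}
where $U_4$ is taken at the coupling $t$. This is obtained by differentiation in
finite volume. It passes to the limit by \eqref{DP} and \eqref{tree}.

Every site $w$ is separated by the modified bonds from $0$ or from $e_1$. Using
\eqref{deriv} with $U_4\le0$ for the corresponding factor, we get, for $t\le J$,
$$
\sum_ws_t(0,w)s_t(e_1,w)\le CJ\sum_{z\in\Pi}(1+|z|)^{2-d}e^{-c|z|/\ell}(1+|z|)^{4-d}
\le CJ\log\ell.
$$
Now sum \eqref{deriv} over $x\in\{0,-e_1,-2e_1,\dots\}$ and $y\in\mathbb H$. The
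left-hand side gives at most $\sum_z|z_1|S^\ell(z)\le C\ell^3$. On the right, by
invariance under translations along $\Pi$, we may fix $z=0$ and sum over all
$x\notin\mathbb H$ instead. The first term then gives at least $J\chi_1^2$, the
second is non-negative, and the third is estimated by \eqref{tree}. Hence
$$
J\chi_1^2\le C\ell^3+CJ^2\ell^4\log\ell.
$$
Taking $J=\ell^{-1/2}$, we obtain $\chi_1^2\le C\ell^{7/2}\log\ell$.
\end{proof}

\subsection{General boundaries}
From now on $W_t$ is a standard Brownian motion in $\R^d$.

\begin{lemma}\label{L.cubes}
For every $\mu>0$ there exists $M=M(\mu,L)$ such that, for $D\in\mathcal D(L)$ and
sites $x,y$,
$$
S_D(x,y)\le\mu|x-y|^{2-d}\quad\text{whenever }|x-y|\ge M(1+\delta(y)).
$$
\end{lemma}

\begin{proof}
We may assume that $y\in D$. Fix $N$ and $k\ge6$. Let $a\ge1+\delta(y)$ be large
and set $r_j=(10L)^ja$. By (D2), for $j=1,\dots,N$ the set
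$B(y,r_j+a)\setminus D$ contains a ball of radius $r_j/L$. Let $Q_j$ be the closed
cube with the same centre, with diameter $r_j/L$ and with sides parallel to the
axes. Then $Q_j\subset B(y,r_j+a)\setminus B(y,5r_{j-1})$. In particular, the cubes
are at distance at least $a$ from $y$ and from each other. Put
$$
D':=\R^d\setminus\bigcup_jQ_j\supset D,\qquad\Omega:=D'\cap B(y,3r_N),\qquad
\varrho(z):=\operatorname{dist}(z,\Omega^c).
$$
Assume that $|x-y|\ge8r_N$ and let $f=S_{D'}(x,\cdot)$. On $B(y,4r_N)$ we have
$f\le F_0:=C|x-y|^{2-d}$.

Consider the Markov chain which starts at $Y_0=y$ and whose step from $z$ has
density $\phi_{\varrho(z)/6}$. Stop it at the first time $T$ with
$\varrho(Y_T)\le k$. We embed the chain in $W$ by stopping on spheres of independent
random radii. A step from $z$ then lasts $c\varrho(z)^2$ on average, and during this
step $\varrho(W_t)\asymp\varrho(z)$. From any point with $\varrho\le s$ the motion
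leaves $\Omega$ within time $s^2$ with probability at least $c_N>0$. So the expected
time it spends in $\{\varrho\le s\}$ before leaving $\Omega$ is at most $C_Ns^2$. It
follows that the chain makes on average at most $C_N$ steps from each layer
$\{s/2<\varrho\le s\}$. By Proposition~\ref{P1},
$$
|f(y)-\e f(Y_T)|\le CF_0\,\e\sum_{i<T}\varrho(Y_i)^{-\varepsilon}
\le C_Nk^{-\varepsilon}F_0.
$$

There are three possibilities for $Y_T$. First, it may lie outside $B(y,2r_N)$. From
any point of $\partial B(y,2r_{j-1})$ the motion hits $Q_j$ before leaving
$B(y,2r_j)$ with probability at least $c$. Hence this case has probability at most
$(1-c)^N$.

Second, $Y_T$ may lie within distance $\sqrt a$ of a $(d-2)$-dimensional face of a
cube. After scaling by $1/a$ these faces have fixed sizes, have capacity zero and are
at distance at least one from the starting point. So the probability of this case
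tends to zero as $a\to\infty$, uniformly in the positions of the cubes.

Otherwise $D'$ coincides in $B(Y_T,\sqrt a/2)$ with a coordinate half-space whose
boundary is within distance $k$ of $Y_T$. Then \eqref{SL1}, with $R=\sqrt a/4$ and
$\ell=\sqrt R$, and Lemma~\ref{L.flat} show that $f(Y_T)=o(F_0)$ as $a\to\infty$.

Altogether,
$$
S_D(x,y)\le f(y)\le F_0\big((1-c)^N+C_Nk^{-\varepsilon}+o(1)\big).
$$
We choose first $N$, then $k$, and then take $a$ to be a large multiple of
$1+\delta(y)$.
\end{proof}

We now improve this to a power decay. Fix a ball $B$ of radius $R\ge1$ and put
$$
X(y):=\sum_{x\in B\cap\Z^d}S_D(y,x)\le CR^2.
$$
Summing \eqref{SL2} over $x$, we get
\begin{equation}\label{X}
X(y)\le C\ell^2+C_0\lambda\sum_zS_D^\ell(y,z)X(z).
\end{equation}
There is $M_1=M_1(L)>1$ such that, for $\ell=M_1(1+\delta(y))$,
$$
C_0\lambda\sum_zS_D^\ell(y,z)(1+|z-y|/\ell)\le1/4.
$$
Indeed, by \eqref{DP} the terms with $|z-y|/\ell$ outside a suitable compact
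subinterval of $(0,\infty)$ give at most $1/8$. By Lemma~\ref{L.cubes}, the remaining
terms give at most $1/8$ if $M_1$ is large.

Choose $\varepsilon\in(0,1)$ with $M_1^\varepsilon\le2$, and let
$X_*:=\sup_yX(y)(1+\delta(y))^{-\varepsilon}<\infty$. Since
$(1+\delta(z))^\varepsilon\le\ell^\varepsilon(1+|z-y|/\ell)$, inequality \eqref{X}
gives
$$
X(y)(1+\delta(y))^{-\varepsilon}\le CR^{2-\varepsilon}+X_*/2
\quad\text{if }1+\delta(y)\le R.
$$
For the other $y$ this follows from $X\le CR^2$. Hence $X_*\le CR^{2-\varepsilon}$, and
so
$$
\sum_{z\in B(y,R)}S_D(y,z)\le CR^2\Big(\frac{1+\delta(y)}R\Big)^\varepsilon.
$$
Insert this bound into \eqref{SL1} with $R=r/2$ and $\ell=R/\log^2R$. This proves
Proposition~\ref{P2} for large $r$. For bounded $r$ it is trivial.

\section{Proof of Theorem \ref{T1}}

\subsection{Comparison with harmonic functions}
We first recall some standard properties of $D\in\mathcal D(L)$, see \cite{JK}. By (D2),
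if $\delta(z)\le r$, then
\begin{equation}\label{BM}
\pr_z\big(W\text{ leaves $D$ before time $r^2$ and before leaving }B(z,3r)\big)\ge c.
\end{equation}
Iterating, we see that $W$ travels a distance $r$ from $z$ inside $D$ with probability
at most $C(\delta(z)/r)^\varepsilon$. In particular, Proposition~\ref{P2} holds also for
$G_D(x,\cdot)$, extended by zero outside $D$. We fix $\varepsilon\in(0,1)$ so small that
these statements and both propositions are valid. Harnack chains along the curves in (D1)
give $\nu=\nu(L)$ such that
\begin{align}
G_D(x,z)&\le C\Big(1+\frac{|y-z|}H\Big)^\nu G_D(x,y)
&&\text{if }\delta(y),\delta(z)\ge H,\ |y-z|\le\frac{|x-y|}{4L},\label{G1}\\
G_D(x,y)&\ge cH^\nu|x-y|^{2-d-\nu}
&&\text{if }\delta(x),\delta(y),|x-y|\ge H.\label{G2}
\end{align}

Let $f=S_D(x,\cdot)$. We allow real $x$, since the pole will always be far from the region
under consideration. Let $O$ be a bounded open set whose $6s$-neighbourhood $O'$ lies in $D$
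and does not contain the pole. Let $\tau_O$ be the exit time of $W$ from $O$. Dynkin's
formula for $f_s$ and Proposition~\ref{P1} give
\begin{equation}\label{dynkin}
|f(y)-\e_yf(W_{\tau_O})|\le Cs^{-\varepsilon}\big(1+s^{-2}\e_y\tau_O\big)\sup_{O'}f,
\quad y\in O.
\end{equation}

\begin{lemma}\label{L.annulus}
Let $D\in\mathcal D(L)$ or $D=\R^d$. Let $n$ be large, $2\le a\le n^{\varepsilon/16}$ and
$|x-o|\le\sqrt n$. Let $\tau$ be the exit time from
$\Omega=\{z\in D:n/a<|z-o|<na\}$. Then, for $y\in\Omega$,
$$
\big|f(y)-\e_y[f(W_\tau);W_\tau\in D]\big|\le Ca^2n^{-\varepsilon^2/17}F_0,\qquad
F_0:=\sup_{|z-o|\ge n/(2a)}f(z).
$$
\end{lemma}

\begin{proof}
Take $s=n^{1-\varepsilon/8}$ and $O=\{z\in\Omega:\delta(z)>6s\}$. As
$\e_y\tau_O\le C(na)^2$, formula \eqref{dynkin} gives
$$
|f(y)-\e_yf(W_{\tau_O})|\le Ca^2n^{-\varepsilon/2}F_0.
$$
(For $y\notin O$ we have $\tau_O=0$.) If $\tau_O=\tau$, then $W_\tau\in D$. It remains to
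bound the contributions of $f(W_{\tau_O})$ and $f(W_\tau)1\{W_\tau\in D\}$ on the event
$\tau_O<\tau$. On this event $\delta(W_{\tau_O})\le6s$. Put $s'=(sn/a)^{1/2}$. The conditional
probability that $W$ afterwards travels a distance $s'$ inside $D$ is at most
$C(s/s')^\varepsilon$. If it does not, then $\delta(W_\tau)\le7s'$. At the points of
$\overline\Omega$ with $\delta\le7s'$, Proposition~\ref{P2} with $r=n/(2a)$ gives
$f\le C(\log n)^4(s'a/n)^\varepsilon F_0$. So both contributions are at most
$C(\log n)^4(sa/n)^{\varepsilon/2}F_0$, which is of the required order.
\end{proof}

\begin{lemma}\label{L.cone}
Let $K$ be a cone from $\mathcal D(L)$, or let $K=\R^d$, $p=0$ and $u\equiv1$. There is
$\kappa>0$ with the following property. If $S_K(x,y)=O(|y|^{2-d-p})$ for some fixed $x$, then
\eqref{T2.1} holds for this $x$ with some $V(x)\ge0$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $K$ and $x$. Apply Lemma~\ref{L.annulus} with $o=0$
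and with $a$ defined by $a^{d+p+1}=n^{\varepsilon^2/17}$. Its error is then
$O(n^{2-d-p}/a)$.

Let $\tau'$ be the exit time from $K\cap\{|z|>n/a\}$ and put
$$
h(y):=\e_y[f(W_{\tau'});\tau'<\infty,W_{\tau'}\in K].
$$
Let $m_j$ be orthonormal Dirichlet eigenfunctions of $K\cap\mathbb S^{d-1}$, with eigenvalues
$p_j(p_j+d-2)$, where $p=p_1<p_2\le\dots$. Separation of variables gives
$$
h(y)=\sum_{j\ge1}c_j\Big(\frac{a|y|}n\Big)^{2-d-p_j}m_j\Big(\frac y{|y|}\Big),\qquad
|c_j|\le C(n/a)^{2-d-p}.
$$
The numbers $p_j$ grow at least like a power of $j$, and $\sup|m_j|$ grows at most like a
power of $p_j$. Therefore, for $|y|\ge n$,
$$
h(y)=V_nu(y)|y|^{2-d-2p}+O\big(|y|^{2-d-p}a^{p-p_2}\big),\qquad0\le V_n\le C.
$$
By the strong Markov property, $h(y)$ differs from the expectation in Lemma~\ref{L.annulus} by
at most the supremum of $f+h$ over $K\cap\{|z|=na\}$. This is $O((na)^{2-d-p})$. Hence, for
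some $\kappa>0$ that depends only on $K$,
$$
f(y)=V_nu(y)|y|^{2-d-2p}+O(n^{2-d-p-\kappa}),\quad y\in K,\ n\le|y|\le4n.
$$
Comparing this relation for $n$ and $2n$ on a fixed ray, we get
$|V_{2n}-V_n|\le Cn^{-\kappa}$. Thus $V_{2^j}=V(x)+O(2^{-j\kappa})$ for some $V(x)\ge0$, and the
lemma follows.
\end{proof}

By \eqref{DP}, the lemma applies to $K=\R^d$ and $x=0$, and the limit is positive. We denote it
by $A$. So, for some $\kappa_0\in(0,1)$,
\begin{equation}\label{bulk}
S(x,y)=A|x-y|^{2-d}+O(|x-y|^{2-d-\kappa_0}).
\end{equation}

\subsection{Points far from the boundary}

\begin{lemma}\label{L.base}
There exists $\kappa_1\in(0,1)$ such that, for all $x,y\in D$ with $n=|x-y|$ large and
$\delta(x),\delta(y)\ge n^{1-\kappa_1}$,
$$
|S_D(x,y)-AG_D(x,y)|\le Cn^{-\kappa_1}G_D(x,y).
$$
\end{lemma}

\begin{proof}
Put $a=n^{\kappa'}$ and $H=n^{1-\kappa_1}$, where
$$
\kappa':=\min\Big\{\frac{\kappa_0}2,\frac{\varepsilon^2}{17(d+1)}\Big\},\qquad
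\kappa_1:=\frac{\kappa'}{\nu+2}.
$$
Apply Lemma~\ref{L.annulus} with $o=x$. Its error is $O(n^{2-d}/a)$. For $G=G_D(x,\cdot)$ the same
formula holds without error. So we have to estimate $f-AG$ on the two spheres.

On the outer sphere both functions are $O((na)^{2-d})$. The inner sphere is hit with probability at
most $a^{2-d}$, and its radius $n/a$ is much smaller than $H$. For $z$ on this sphere we have
$0\le|x-z|^{2-d}-G(z)\le H^{2-d}$. Lemma~\ref{L.remove} and \eqref{bulk} then give
$$
|f(z)-AG(z)|\le C(n/a)^{2-d-\kappa_0}+CH^{2-d}(\log n)^4.
$$
Since $H\ge n/\sqrt a$, we conclude that $|f(y)-AG(y)|\le Cn^{2-d-\kappa'}$. It remains to note that
$G(y)\ge cn^{2-d-\nu\kappa_1}$ by \eqref{G2}.
\end{proof}

\subsection{Approaching the boundary}
We start with a version of the classical Carleson estimate. Set $b=5/\varepsilon$ and
$H'=H(\log H)^b$. Let $g$ be either $S_D(x,\cdot)$ or $G_D(x,\cdot)$. By Proposition~\ref{P2}, for
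large $H$ we have $g(z)\le\frac12\sup_{B(z,H')}g$ whenever $\delta(z)<H$ and $|z-x|\ge2H'$. Moreover,
$g\le1$ outside $B(x,1)$. Iterating $N$ times, we obtain, for $|z-x|\ge(N+2)H'$,
\begin{equation}\label{carleson}
g(z)\le2^{-N}+\max_{0\le j<N}2^{-j}\sup\{g(w):\ \delta(w)\ge H,\ |w-z|\le jH'\}.
\end{equation}
Here and below the supremum of the empty set is zero. Write $l_n:=(\log n)^{b+3}$.

\begin{lemma}\label{L.step}
Let $H_0\le H\le n^{1-\kappa_1/2}$, where $H_0=H_0(L)$ is sufficiently large. Let
$n/2\le|x-y|\le2n$, $\delta(x)\ge1$ and $\delta(y)\ge H/2$. Put $f=S_D(x,\cdot)$ and
$G=AG_D(x,\cdot)$. If
$$
|f(w)-G(w)|\le\vartheta G(w)\quad\text{for all $w\in B(y,Hl_n)$ with }\delta(w)\ge H,
$$
then
$$
|f(y)-G(y)|\le\big(\vartheta+C(1+\vartheta)H^{-\varepsilon^2/10}\big)G(y).
$$
\end{lemma}

\begin{proof}
We may assume that $\delta(y)<H$. Apply \eqref{carleson} with $N=\lceil\log^2n\rceil$ at the points of
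$B(y,2H\log^2H)$. All points $w$ that occur lie in $B(y,Hl_n)$, so the assumption and \eqref{G1} apply
to them. Also $2^{-N}\le G(y)$ by \eqref{G2}. Thus
$$
f+G\le F_0:=C(1+\vartheta)(\log H)^{b\nu}G(y)\quad\text{on }B(y,2H\log^2H).
$$
Let $s=H^{1-\varepsilon/8}$, and let $\tau$ be the exit time from
$$
O:=\{z\in B(y,H\log^2H):\ 6s<\delta(z)<H\}.
$$
By \eqref{BM}, $\e_y\tau\le CH^2$, and the probability that $|W_\tau-y|=H\log^2H$ is at most
$Ce^{-c\log^2H}$. Since $G$ is harmonic, \eqref{dynkin} gives
$$
|f(y)-G(y)|\le\e_y|f(W_\tau)-G(W_\tau)|+CH^{-\varepsilon/2}F_0.
$$
If $\delta(W_\tau)=6s$, then Proposition~\ref{P2} with $r=H$ shows that
$$
f(W_\tau)+G(W_\tau)\le C(\log H)^4H^{-\varepsilon^2/8}F_0.
$$
The event $\delta(W_\tau)=H$ contributes at most $\vartheta\e_yG(W_\tau)=\vartheta G(y)$. Adding these
bounds, we get the claim.
\end{proof}

Fix a large $n$. Let $\Theta(H)$ be the supremum of the left-hand side of \eqref{T1.1} over all real
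$x,y$ with
$$
\delta(x),\delta(y)\ge H,\qquad\big||x-y|-n\big|\le4Hl_n.
$$
Put $H_*=n^{1-\kappa_1/2}$. By Lemma~\ref{L.base}, $\Theta(H)\le Cn^{-\kappa_1}$ for
$H_*/2\le H\le H_*$.

Let $H_0\le H\le H_*$ and take a pair $x,y$ from the definition of $\Theta(H/2)$. If
$x'\in B(x,Hl_n)$, $w\in B(y,Hl_n)$ and $\delta(x'),\delta(w)\ge H$, then the pair $x',w$ is admitted in
$\Theta(H)$. We apply Lemma~\ref{L.step} first at the point $x$, with each such $w$ as the pole. Then we
apply it at the point $y$, with the pole $x$. This gives
$$
1+\Theta(H/2)\le\big(1+CH^{-\varepsilon^2/10}\big)^2\big(1+\Theta(H)\big).
$$
Consequently, for all $H\in[H_0,H_*]$,
$$
1+\Theta(H)\le(1+Cn^{-\kappa_1})\prod_{j=1}^\infty\big(1+C(2^jH)^{-\varepsilon^2/10}\big)^2
\le1+CH^{-2\kappa},
$$
where $2\kappa=\min\{\kappa_1,\varepsilon^2/10\}$. Given $x$ and $y$, take $n=|x-y|$ and
$H=\min\{\delta(x),\delta(y),H_*\}$. Then $H^2\ge\min\{\delta(x),\delta(y),n\}$, and \eqref{T1.1} follows.

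\section{Proof of Theorem \ref{T2} and of the corollaries}

\subsection{Proof of Theorem \ref{T2}}
Fix a site $x\in K$. We claim that $S_K(x,y)=O(|y|^{2-d-p})$ on the set $\{\delta(y)\ge H\}$, for a large
constant $H$ which may depend on $x$. If $x\notin K_*$, then $S_K(x,\cdot)$ vanishes on this set. If
$x\in K_*$, then \eqref{move} allows us to replace $x$ by a site far from $\partial K$, and the claim
follows from Theorem~\ref{T1} and \eqref{Gcone}. Applying \eqref{carleson} with
$N=\lceil|y|^{1/2}\rceil$, we extend the bound to all $y$. Now Lemma~\ref{L.cone} gives \eqref{T2.1}.

Let $y\to\infty$ along a ray in $K$, and compare \eqref{T2.1} with \eqref{T1.1} and \eqref{Gcone}. After
decreasing $\kappa$ if necessary, we get $V(x)=Au(x)(1+O(\delta(x)^{-\kappa}))$. In particular, $V$ is
positive far from $\partial K$, and by \eqref{move} it is positive on $K_*$. For $x\notin K_*$ the function
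$S_K(x,\cdot)$ eventually vanishes along the ray, so $V(x)=0$.

\subsection{Proof of Corollary \ref{C1}}
The wedge is invariant under translation by $e_d$. By \eqref{move}, we may therefore assume that
$\delta(x)$ is large. Then Theorem~\ref{T1} reduces the claim to the same claim for the Green function. Let
$p_t$ be the Dirichlet heat kernel of the planar sector, with both arguments equal to the projection of
$x$. Its Bessel expansion shows that $p_t\asymp t^{-1-\pi/\alpha}$ for $t\ge1$, and $p_t\le1/t$ for all $t$.
Hence
$$
G_{K_\alpha}(x,x+ne_d)=c\int_0^\infty t^{1-d/2}e^{-n^2/(2t)}p_t\,dt\asymp n^{2-d-2\pi/\alpha}.
$$

\subsection{Proof of Corollary \ref{C2}}
Since $nD\in\mathcal D(L)$, the variance converges to the stated value by Theorem~\ref{T1}, \eqref{DP} and
dominated convergence. Odd moments vanish. By Proposition 12.1 of \cite{A82}, a $2k$-point function differs
from its Wick sum by at most $3/2$ times the sum, over all quadruples of the points, of $|U_4|$ multiplied
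by the Wick sum of the remaining points. By \eqref{tree} and \eqref{DP},
$$
n^{-2(d+2)}\sum_{x_1,\dots,x_4\in nD}|U_4(x_1,\dots,x_4)|=O(n^{-2(d+2)}n^dn^8)=O(n^{4-d}).
$$
Thus all moments converge to those of the normal law.

\end{document}
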